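\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\oG}{\overline G}
\newcommand{\gp}[2]{(#1\mid #2)}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Approximate fibrations of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated group fibres approximately if it carries a non-zero homogeneous quasimorphism whose quasikernel is a geometrically finitely generated approximate group. We prove that a torsion-free hyperbolic group fibres approximately whenever it has no cyclic splitting and its boundary is not planar. This covers the fundamental groups of all closed negatively curved manifolds of dimension at least four, and all torsion-free hyperbolic groups with Menger curve boundary. Some of the latter have positive first $\ell^2$-Betti number, so this classical obstruction to fibring disappears for approximate groups. If planar boundaries are allowed, we still obtain a quasimorphism with coarsely connected superlevel sets.
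\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to show that most hyperbolic groups fibre over the real line, once homomorphisms are replaced by quasimorphisms and subgroups by approximate subgroups. We first explain where the problem comes from, then state our results, and finally outline the proof.

\subsection{From fibrations to approximate fibrations}

\begin{remark}[Algebraic fibrations]
A finitely generated group \emph{fibres algebraically} if it maps onto $\Z$ with finitely generated kernel. Such maps are detected by the invariant of Bieri, Neumann and Strebel \cite{BNS}. There are two classical obstructions to their existence, and neither can be removed by passing to a subgroup of finite index. One is Property (T). The other is a positive first $\ell^2$-Betti number: by work of L\"uck \cite{Lueck} and Gaboriau \cite{Gaboriau}, we have $b_1^{(2)}(G)=0$ as soon as $G$ has an infinite, finitely generated normal subgroup of infinite index. For infinite virtually RFRS groups, Kielak \cite{Kielak} proved that $b_1^{(2)}$ is the only obstruction to virtual fibring.
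\end{remark}

A non-elementary hyperbolic group need not map onto $\Z$, but it always has an infinite-dimensional space of homogeneous quasimorphisms \cite{EF}. These have no kernels. Cordes, Hartnick and Toni\'c \cite{CHT} showed that they do have \emph{quasikernels}, and that these approximate groups can be studied by the methods of geometric group theory.

\begin{definition}\label{DefFib}
Let $G$ be a finitely generated group. Let $\phi\colon G\to\R$ be a homogeneous quasimorphism, with defect $D(\phi):=\sup|\phi(gh)-\phi(g)-\phi(h)|$.
\begin{enumerate}[(i)]
\item For large $T$ the sets $\Lambda_T:=\{g\in G : |\phi(g)|\le T\}$ are mutually commensurable, conjugation-invariant approximate subgroups. They are called the \emph{quasikernels} of $\phi$ \cite[Ch.~2]{CHT}.
\item A quasikernel is \emph{geometrically finitely generated} if it is coarsely connected in a word metric of $G$. This means that, for some $r$, any two of its points are joined inside it by a chain with steps of length at most $r$ \cite[Ch.~3]{CHT}.
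\item We call $\phi$ an \emph{approximate fibration} if $\phi\neq0$ and its quasikernels are geometrically finitely generated. We then say that $G$ \emph{fibres approximately}.
\end{enumerate}
\end{definition}

A homomorphism onto $\Z$ is an approximate fibration precisely if its kernel is finitely generated. In general, the quasikernel of an approximate fibration quasi-acts geometrically on a connected, locally finite graph \cite[Ch.~4]{CHT}, which plays the role of the fibre.

\begin{remark}[Earlier work]
Approximate fibrations have been studied from several directions.
\begin{itemize}
\item Free groups of rank at least two have none. In a general non-elementary hyperbolic group, the quasikernel of an approximate fibration is never quasi-convex \cite[Ch.~6]{CHT}.
\item Heuer and Kielak \cite{HK} extended Bieri--Neumann--Strebel theory to quasimorphisms. They proved that their \emph{quasi-BNS invariant} is open, and they related it to finite generation of quasikernels and to Novikov homology.
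\item Calegari and Loukidou \cite{CL} call approximate fibrations \emph{uniform quasimorphisms}. They showed that on the fundamental group of a closed hyperbolic $3$-manifold such a quasimorphism gives rise to a faithful action on a circle.
\end{itemize}
The examples on hyperbolic groups that we know of come from three sources: algebraic fibrations and their perturbations, foliations and flows on $3$-manifolds, and pullback along epimorphisms with infinite, finitely generated kernel, as in the Rips construction. Each source requires special structure, and all the resulting groups satisfy $b_1^{(2)}=0$.
\end{remark}

This leaves the basic existence problem of the theory. We state it in our own words.

\begin{problem}\label{Prob}
Which hyperbolic groups fibre approximately? In particular, do the fundamental groups of closed hyperbolic manifolds of dimension at least four fibre approximately, and is $b_1^{(2)}>0$ an obstruction?
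\end{problem}

\subsection{Statement of results}

A \emph{cyclic splitting} is a non-trivial amalgam or HNN decomposition over a trivial or infinite cyclic group. A space is \emph{planar} if it embeds in $S^2$.

\begin{theorem}[Existence of approximate fibrations]\label{Main}
Let $G$ be a torsion-free hyperbolic group without cyclic splittings whose boundary is not planar. Then $G$ fibres approximately. Moreover, every homogeneous quasimorphism on $G$ is a difference of two approximate fibrations.
\end{theorem}

No passage to a subgroup of finite index is needed. The following corollary answers both specific questions of Problem \ref{Prob}.

\begin{corollary}[Examples]\label{Examples}
The following groups fibre approximately.
\begin{enumerate}[(i)]
\item The fundamental group of any closed negatively curved manifold of dimension at least four. This includes the torsion-free uniform lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, which have Property (T).
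\item Any torsion-free hyperbolic group with Menger curve boundary. This includes, with overwhelming probability, random groups of density less than $\frac12$.
\item Some torsion-free hyperbolic groups with $b_1^{(2)}>0$.
\end{enumerate}
\end{corollary}

By (iii), the theorem of L\"uck and Gaboriau fails for normal approximate subgroups. One half of Theorem \ref{Main} needs no assumption on the boundary.

\begin{theorem}[The one-sided case]\label{OneSided}
Every non-trivial torsion-free hyperbolic group without cyclic splittings carries a non-zero homogeneous quasimorphism $\phi$ whose superlevel sets $\{\phi\geq t\}$ are all coarsely connected.
\end{theorem}

In the language of \cite{HK}, the quasi-BNS invariant of such a group is non-empty.

\begin{remark}[On the hypotheses]
The assumption on the boundary cannot be dropped from Theorem \ref{Main}. The fundamental group of the Weeks manifold has no faithful action on a circle \cite{CD}, so by \cite{CL} it does not fibre approximately. Theorem \ref{OneSided} nevertheless applies to it. We do not treat groups with torsion or with cyclic splittings, and we do not decide which groups with planar boundary fibre approximately.
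\end{remark}

\subsection{Outline of the proof}

From \cite{CHT} we take the idea of treating the quasikernel as a metric space, so that its finite generation becomes a question of connectivity. We also follow \cite[Ch.~6]{CHT} in studying counting quasimorphisms through their behaviour along geodesic rays. There the quasimorphism is given and the rays are determined from it. Here we construct connected families of rays first and then build a quasimorphism to fit them.

Section \ref{SecCriterion} reduces the problem to finding two finite connected sets on which $\phi$ is large and of opposite signs. This is a version of the finite criteria in \cite{BNS,HK}. Section \ref{SecCounting} recalls the counting quasimorphisms of Epstein and Fujiwara \cite{EF,Fujiwara}, whose defect does not depend on the family of segments being counted. To use them we need a continuum in $\partial G$ such that no long segment of a ray to it is ever traversed backwards by a translate of another such ray.

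Producing such continua is the new step, and it occupies Sections \ref{SecScaffolds} and \ref{SecItineraries}. We refine a continuum scale by scale, much as in the construction of quasi-arcs in \cite{BK,Mackay}. Each refinement uses one of two finite graphs in general position, and the choice can be read off from every ray. Making these choices in a pattern without mirror symmetry gives the rays a direction. The proofs are completed in Section \ref{SecProofs}. Appendix \ref{AppBoundary} collects the topological background.

\section{A criterion for geometric finite generation}\label{SecCriterion}

In this section we fix notation and reduce the problem to finitely many inequalities.

\begin{notation}[General setting]\label{Setting}
Throughout, $G$ is a non-elementary torsion-free hyperbolic group and $S\not\ni1$ is a finite symmetric generating set. We write $X$ for the Cayley graph, $d$ for its metric, and $|g|:=d(1,g)$. We fix a metric $\rho$ on the compactification $\oG=G\cup\partial G$.

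The Gromov product on $\oG$ is denoted by $\gp xy_p$. We omit the base point if $p=1$, and we put $\gp x\Theta:=\sup_{y\in\Theta}\gp xy$ for a set $\Theta$. A \emph{ray} is a geodesic ray in $X$ starting at $1$, and rays are evaluated at integer times. The symbol $O(1)$ denotes a quantity bounded in terms of the hyperbolicity constant of $X$.

We use the following standard facts \cite[Ch.~III.H]{BH}, in which $\delta$ and $c$ are positive integers of size $O(1)$.
\begin{enumerate}[(H1)]
\item We have $\gp xz_p\geq\min\{\gp xy_p,\gp yz_p\}-\delta$. The product is $G$-invariant. It changes by at most $r$ if the base point, or an argument lying in $G$, is moved by a distance $r$.
\item We have $\gp g{gx}\geq|g|-\gp{g^{-1}}x-O(1)$ for $g\in G$ and $x\in\oG$. If $\gamma$ is a ray to $\eta$, then $\gp{\gamma(t)}\eta\geq t-O(1)$.
\item We have $\rho(x,y)\to0$ uniformly as $\gp xy\to\infty$. In $\partial G$ we have $\gp\eta{\eta'}\to\infty$ as $\eta'\to\eta$.
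\item Rays to $\eta$ and $\eta'$ are $c$-close at time $t$ if $\gp\eta{\eta'}\geq t$. Geodesic rays from adjacent vertices to the same boundary point are $c$-close at all times.
\end{enumerate}
\end{notation}

\begin{definition}
A finite set $A\subset G$ is \emph{linking} if it spans a connected subgraph of $X$ and $A\cap sA\neq\emptyset$ for all $s\in S$.
\end{definition}

If $A$ is linking and $g,g'$ are adjacent vertices, then $gA\cup g'A$ is connected. Hence $YA$ is connected whenever $Y\subset G$ is.

\begin{proposition}[Finite criterion]\label{Criterion}
Let $\phi$ be a homogeneous quasimorphism on $G$.
\begin{enumerate}[(i)]
\item If $\phi>D(\phi)$ on some linking set $A^+$, then all superlevel sets of $\phi$ are coarsely connected.
\item If in addition $\phi<-D(\phi)$ on some linking set $A^-$, then $\phi$ is an approximate fibration.
\end{enumerate}
\end{proposition}

\begin{proof}
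There are constants $0<\lambda\le b$ with the following properties. Right multiplication by an element of $A^+$ increases $\phi$ by an amount in $[\lambda,b]$. In case (ii), right multiplication by an element of $A^-$ decreases $\phi$ by such an amount. The values of $\phi$ at adjacent vertices differ by at most $b$. Fix $a_\pm\in A^\pm$.

(i) Let $x,y\in\{\phi\geq t\}$ and let $Y$ be a finite connected set containing both. For large $k$ the connected set $Y(A^+)^k$ lies in $\{\phi\geq t\}$. It contains $xa_+^k$ and $ya_+^k$. These points are joined to $x$ and $y$ inside $\{\phi\geq t\}$ by steps of length $|a_+|$.

(ii) Let $T\geq b$. Define a retraction $\pi\colon G\to\Lambda_T$ recursively by
\[
\pi(g):=\pi(ga_-)\ \text{ if }\phi(g)>T,\qquad \pi(g):=\pi(ga_+)\ \text{ if }\phi(g)<-T .
\]
The recursion terminates since $T\geq b$. There is $r$ such that $d(g,\pi(g))\le r$ whenever $|\phi(g)|\le T+b$. It suffices to show that, for adjacent vertices $g$ and $g'$, the points $\pi(g)$ and $\pi(g')$ are joined in $\Lambda_T$ by steps of length at most $2r+1$.

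Put $\nu:=\max\{|\phi(g)|,|\phi(g')|\}$. We argue by induction on $\lceil\nu/\lambda\rceil$. If $\nu\le T+b$, then one step suffices. Otherwise we may assume by symmetry that $\phi(g),\phi(g')>T$. On the connected set $gA^-\cup g'A^-$ we then have $0\le\phi\le\nu-\lambda$. Apply the induction hypothesis to the edges of a path in this set from $ga_-$ to $g'a_-$. This joins $\pi(ga_-)=\pi(g)$ to $\pi(g'a_-)=\pi(g')$.
\end{proof}

\section{Counting quasimorphisms of uniform defect}\label{SecCounting}

The construction in this section is due to Epstein and Fujiwara \cite{EF,Fujiwara}. We include the proof because we count a large family of segments at once and need constants that do not depend on the family.

\begin{construction}[Counting segments]
Let $\cW\subset G\times G$ be a $G$-invariant set of pairs $(p,q)$ with $d(p,q)\geq2$. A \emph{route} from $x$ to $y$ is a finite sequence of vertices beginning at $x$ and ending at $y$. A step $(p,q)$ of a route costs $d(p,q)-1$ if $(p,q)\in\cW$, and $d(p,q)$ otherwise. Let $d_\cW(x,y)$ be the least total cost of a route from $x$ to $y$, and call the routes attaining it \emph{optimal}. Put
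\[
f_\cW(g):=d_\cW(g,1)-d_\cW(1,g).
\]
\end{construction}

The function $d_\cW$ is $G$-invariant and satisfies the triangle inequality as well as $d_\cW\le d$. In general it is not symmetric.

\begin{lemma}[Uniform defect]\label{Counting}
There are positive integers $M,D=O(1)$ such that the following hold for every $\cW$.
\begin{enumerate}[(i)]
\item Let $(p,q)$ be a step of an optimal route from $x$ to $y$. Then $p$ and $q$ lie within $M$ of every geodesic from $x$ to $y$, and
\[
d(q,y)\le d(p,y)-d(p,q)+2M.
\]
\item The function $f_\cW$ is a $2$-Lipschitz quasimorphism of defect at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Join consecutive vertices of the route by geodesics, obtaining a path $\alpha$. Inserting a vertex of $\alpha$ into the route raises the cost by at most $1$, and every step costs at least half its length.

Consider a subpath of $\alpha$ of length $l$ from $u$ to $v$. Insert $u$ and $v$, and replace the part between them by a single step. Optimality gives $l/2\le d(u,v)+2$. Thus $\alpha$ is a quasi-geodesic with absolute constants. By the Morse lemma, each of its subpaths is within Hausdorff distance $M=O(1)$ of any geodesic with the same endpoints. Applying this to $\alpha$ and to its subpath from $p$ to $y$ gives both claims.

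(ii) Let $z$ be a vertex on a geodesic from $x$ to $y$. Inserting a vertex of $\alpha$ that is $M$-close to $z$ shows that
\[
0\le d_\cW(x,z)+d_\cW(z,y)-d_\cW(x,y)\le2M+1 .
\]
The function $F(x,y):=d_\cW(y,x)-d_\cW(x,y)$ is $G$-invariant, antisymmetric, and $2$-Lipschitz in each variable. By the displayed inequality, $F(x,y)=F(x,o)+F(o,y)+O(1)$ whenever $o$ is $O(1)$-close to a geodesic from $x$ to $y$. Take for $o$ a centre of a geodesic triangle with vertices $1,g,gh$. Then $F(1,gh)=F(1,g)+F(g,gh)+O(1)$, which is the claim.
\end{proof}

\begin{notation}\label{Fellow}
We fix $M'=O(1)$ with the following property. If the corresponding endpoints of two geodesic segments are $M$-close, then the segments are $M'$-close at all times at which both are defined.
\end{notation}

\section{Scaffolds in the boundary}\label{SecScaffolds}

We now place two finite graphs in $\partial G$ in general position with respect to all their translates. Each has enough redundancy to stay connected when a bounded number of points must be avoided.

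\begin{definition}
A compact metric space has property $(A_q)$ if any $q$ paths in it can be uniformly approximated by $q$ paths whose images have no point common to all of them.
\end{definition}

Property $(A_2)$ is known as the \emph{disjoint arcs property}, and it implies $(A_3)$. In Sections \ref{SecScaffolds} and \ref{SecItineraries} we assume that \emph{$\partial G$ is a Peano continuum with property $(A_3)$}. We say so explicitly when we need $(A_2)$.

\begin{construction}[Scaffolds]
Put $H:=S\cup\{1\}$ and $\mu:=|H|+1$. Every non-trivial element of $G$ has exactly two fixed points in the uncountable set $\partial G$. We can therefore choose disjoint sets $V_0,V_1\subset\partial G$ of $2\mu+1$ points each, such that all these points have trivial stabilizers and lie in distinct orbits.

For $i\in\{0,1\}$, join each pair of distinct points of $HV_i$ by $2\mu+1$ paths. The union $\Gamma_i$ of these paths is called a \emph{scaffold}.
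\end{construction}

\begin{lemma}[General position]\label{GenPos}
The paths can be chosen so that the following hold.
\begin{enumerate}[(i)]
\item For each $\zeta\in\partial G$ there are at most $|H|$ elements $y\in G$ with $y\zeta\in\Gamma_0$.
\item No three of the paths joining a given pair of points have a common point other than these two points.
\item If $\partial G$ has $(A_2)$, then $\Gamma_1\cap y\Gamma_0=\emptyset$ for all $y\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=2$ if $(A_2)$ holds, and $q=3$ otherwise. The families $(p_e)$ of paths $[0,1]\to\partial G$ with the prescribed endpoints form a non-empty complete metric space. Let $N$ be the countable set consisting of $G(V_0\cup V_1)$ and the fixed points of the non-trivial elements of $G$. We impose countably many conditions, in which $I$ and $I_a$ denote closed subintervals of $(0,1)$ with rational endpoints.
\begin{enumerate}[(a)]
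\item $x\notin p_e(I)$, for all $e$, all $I$ and all $x\in N$.
\item $\bigcap_{a=1}^q h_ap_{e_a}(I_a)=\emptyset$, whenever $h_1,\dots,h_q\in G$ and the sets $\{e_a\}\times I_a$ are pairwise disjoint.
\end{enumerate}

Each condition is open. To see that it is dense, note that $\partial G$ is uniformly locally path-connected. Hence a path sufficiently close to $p_e|_I$ extends to a path which is close to $p_e$ and agrees with $p_e$ outside a given neighbourhood of $I$. For (b), apply $(A_q)$ to the paths $h_ap_{e_a}|_{I_a}$. For (a), apply $(A_q)$ to $q$ copies of $p_e|_I$; one of the resulting paths misses $x$.

By Baire's theorem some family satisfies all the conditions. For this family, the points $p_e(t)$ with $0<t<1$ lie outside $N$. Moreover, each orbit contains $p_e(t)$ for fewer than $q$ pairs $(e,t)$ with $0<t<1$. This gives (ii) and (iii).

For (i), if $\zeta\in GV_0$, then its orbit meets $\Gamma_0$ in exactly $|H|$ points. Any other orbit meets $\Gamma_0$ in at most $2\le|H|$ points. All points of $\Gamma_0$ have trivial stabilizer, so (i) follows.
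\end{proof}

We fix such scaffolds from now on. The next lemma plays the part that the blockers of \cite[App.~B]{CHT} play in free groups: it provides connections which avoid prescribed patterns.

\begin{lemma}[Avoiding finitely many directions]\label{Avoid}
There is $R_0\geq0$ with the following property. For each $i\in\{0,1\}$ and each $E\subset G$ with $|E|\le\mu$, there is a continuum $\cL_i(E)\subset\Gamma_i$ which contains all but at most $\mu$ points of $HV_i$ and satisfies
\[
\gp e\omega\le R_0\qquad\text{for all }e\in E,\ \omega\in\cL_i(E).
\]
\end{lemma}

\begin{proof}
Choose $\varepsilon_1>0$ so that no point of $\oG$ is at $\rho$-distance less than $\varepsilon_1$ from two points of $HV_i$. By Lemma \ref{GenPos}(ii) and compactness, there is $\varepsilon>0$ with the following property. A point at distance at least $\varepsilon_1$ from distinct points $v,v'\in HV_i$ is $\varepsilon$-close to at most two of the paths joining them.

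Call $v\in HV_i$ \emph{good} if $\rho(v,E)\geq\varepsilon_1$. All but at most $\mu$ points are good. Of the $2\mu+1$ paths joining two good points, at least one stays at distance $\varepsilon$ or more from $E$. Let $\cL_i(E)$ be the union of one such path for each pair of good points. The bound on the Gromov product follows from (H3).
\end{proof}

\section{Continua with prescribed itineraries}\label{SecItineraries}

In this section we use the scaffolds to construct two continua whose rays have a recognizable direction.

\subsection{Refining a continuum}

\begin{definition}
A continuum $Z\subset\partial G$ is \emph{linking} if $Z\cap sZ\neq\emptyset$ for all $s\in S$. For an integer $j\geq0$, we denote by $Z[j]$ the set of vertices within distance $c$ of $\gamma(j)$ for some ray $\gamma$ to a point of $Z$.
\end{definition}

\begin{lemma}\label{Discretize}
If $Z$ is a linking continuum, then $Z[j]$ is a linking subset of $G$.
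\end{lemma}

\begin{proof}
The set $Z[j]$ is finite. By (H3) and (H4), the component of $Z[j]$ containing $\gamma(j)$ depends only on the endpoint of $\gamma$, and it does so in a locally constant way. Since $Z$ is connected, so is $Z[j]$. Now suppose that $\eta,s\eta\in Z$, and let $\gamma$ be a ray to $\eta$. Then both $\gamma(j)$ and $s\gamma(j)$ belong to $Z[j]$, by (H4).
\end{proof}

\begin{construction}[Refinement]\label{Refinement}
Suppose that for each $g\in G$ we are given a set $E(g)\subset G$ with $g^{-1}\in E(g)$ and $|E(g)|\le\mu$. The \emph{refinement of type $i$ at time $j$} of a linking continuum $Z$ is
\[
Z':=\bigcup_{g\in Z[j]}g\,\cL_i(E(g)).
\]
This is again a linking continuum, as we now check using $|V_i|>2\mu$.

If $g,gs\in Z[j]$ with $s\in S$, then some $v\in V_i$ satisfies $sv\in\cL_i(E(g))$ and $v\in\cL_i(E(gs))$. So the pieces indexed by $g$ and $gs$ meet in $gsv$. Since $Z[j]$ is connected, so is $Z'$.

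Given $s\in S$, choose $g$ with $g,sg\in Z[j]$, and choose $v\in V_i$ lying in both $\cL_i(E(g))$ and $\cL_i(E(sg))$. Then $Z'$ contains both $gv$ and $sgv$.
\end{construction}

\begin{lemma}[Reading off the itinerary]\label{Itinerary}
There is a constant $C=2R_0+O(1)$ with the following property. Let $m\geq\delta$ be an integer. Let $Z$ be obtained from $\partial G$ by successive refinements at times $j_1<\dots<j_k$, where $j_{a+1}-j_a\geq m$. Let $\gamma$ be a ray to a point of $Z$, and let $j$ be one of these times, of type $i$. Then there are $g\in G$ and $\omega\in\Gamma_i$ such that
\begin{enumerate}[(i)]
\item $d(g,\gamma(j))\le C$,
\item $\gp{g^{-1}\gamma(j+m)}\omega\geq m-C$,
\item $\gp e\omega\le R_0$ for all $e\in E(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_a$ be the continuum after $a$ refinements, and let $\eta=\eta_k$ be the endpoint of $\gamma$. Working downwards, write $\eta_a=g_a\omega_a$ as in Construction \ref{Refinement}. Then choose $\eta_{a-1}\in Z_{a-1}$ admitting a ray that is $c$-close to $g_a$ at time $j_a$. Property (iii) holds for $g_a$ and $\omega_a$ by Lemma \ref{Avoid}.

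Since $g_a^{-1}\in E(g_a)$, (H2) gives
\[
\gp{g_a}{\eta_a}\geq j_a-R_0-O(1)\quad\text{and}\quad\gp{g_a}{\eta_{a-1}}\geq j_a-O(1).
\]
Hence $\gp{\eta_a}{\eta_{a-1}}\geq j_a-R_0-c_1$ for some $c_1=O(1)$. Because $m\geq\delta$, downward induction using (H1) shows that $\gp\eta{\eta_{a-1}}\geq j_a-R_0-c_1-\delta$. Consequently
\[
\gp\eta{\eta_a}\geq j_a+m-R_0-O(1)\qquad(1\le a\le k),
\]
the case $a=k$ being trivial.

It follows from (H1) and (H2) that $\gp{g_a}{\gamma(j_a)}\geq j_a-R_0-O(1)$. Together with $|g_a|\le j_a+c$ this gives (i). In the same way,
\[
\gp{\gamma(j_a+m)}{\eta_a}\geq j_a+m-R_0-O(1).
\]
Moving the base point from $1$ to $g_a$ lowers this product by at most $j_a+c$. Translating by $g_a^{-1}$ then gives (ii).
\end{proof}

\subsection{A schedule without mirror symmetry}

The constant $C$ depends neither on $m$ nor on the sets $E(g)$. We may therefore make the following choices in order.

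\begin{construction}[Choice of constants]\label{Constants}
Fix an integer
\[
L>2C+M'+R_0+\delta .
\]
We claim that there is $R$ such that, for every $z\in G$, at most $|H|$ elements $y$ with $|y|\le2L$ satisfy $\gp{y^{-1}z}{\Gamma_0}\geq R$. Otherwise there would be a set $Y$ of $|H|+1$ elements and a sequence $z_k\to\zeta\in\oG$ with $\gp{y^{-1}z_k}{\Gamma_0}\to\infty$ for all $y\in Y$. By (H3) we would have $y^{-1}\zeta\in\Gamma_0$ for all $y\in Y$, contrary to Lemma \ref{GenPos}(i).

Fix such an $R$. Then the sets
\begin{equation}\label{DefE}
E(g):=\{g^{-1}\}\cup\{y\in G : |y|\le2L,\ \gp{(gy)^{-1}}{\Gamma_0}\geq R\}
\end{equation}
have at most $\mu$ elements. We use them in all refinements.

If $(A_2)$ holds, then by Lemma \ref{GenPos}(iii) and (H3) there is $R'$ such that
\begin{equation}\label{Separated}
\gp\omega{y\omega'}\le R'\qquad(\omega\in\Gamma_1,\ \omega'\in\Gamma_0,\ |y|\le2C+M').
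\end{equation}
Otherwise put $R':=0$. Finally, fix an integer
\[
m>\max\{L,\ 4M,\ R+C+M'+\delta,\ R'+3C+2M'+\delta\}
\]
and put $B:=4m(m+1)$.
\end{construction}

\begin{construction}[The continua $Z^+$ and $Z^-$]\label{Schedule}
Define $w\colon\Z\to\{0,1\}$ by $w(a)=0$ if $a\equiv0,1,3\pmod6$, and $w(a)=1$ otherwise. No reflection $a\mapsto k-a$ of $\Z/6\Z$ preserves the set $\{0,1,3\}$.

Let $n\in\mathbb N$ and $\sigma\in\{+,-\}$. We assign the type $w(\sigma a)$ to the $a$-th \emph{block} $[aB,(a+1)B)$. The \emph{scheduled times} are the following integers in $[0,n]$:
\begin{itemize}
\item the multiples of $m$ that lie in blocks of type $0$;
\item the multiples of $m+1$ that lie in blocks of type $1$.
\end{itemize}
Since $B$ is divisible by both $m$ and $m+1$, consecutive scheduled times differ by at least $m$. Let $Z^\sigma$ be the linking continuum obtained from $\partial G$ by refining at each scheduled time, with the type of its block.
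\end{construction}

\begin{proposition}[Rays have a direction]\label{Direction}
Let $\gamma$ and $\gamma'$ be rays to points of $Z^\sigma$ and $Z^{\sigma'}$ respectively. Let $I\subset[0,n]$ be an interval of length $9B$, and let $\iota(u)=\theta\pm u$, where $\theta\in\Z$ and $\iota(I)\subset[0,n]$. Suppose that some $h\in G$ satisfies
\[
d\big(h\gamma'(u),\gamma(\iota(u))\big)\le M'\qquad\text{for all }u\in I\cap\Z .
\]
\begin{enumerate}[(i)]
\item If $\iota$ is decreasing, then $\sigma\neq\sigma'$.
\item If $\iota$ is increasing and $\partial G$ has $(A_2)$, then $\sigma=\sigma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the conclusion fails. We first match up two scheduled times of different types. Put $\kappa(u):=\theta-L-u$ in case (i), and $\kappa(u):=\theta+u$ in case (ii).

There is $k\in\Z$ such that, for every $a$, the image of the $a$-th block under $\kappa$ overlaps another block in an interval of length at least $B/2$. This other block has number $k-a$ in case (i), and $k+a$ in case (ii). Since the conclusion fails, in both cases its type in the schedule of $Z^\sigma$ is $w(\sigma k-\sigma'a)$. The type of the $a$-th block in the schedule of $Z^{\sigma'}$ is $w(\sigma'a)$.

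The interval $I$ contains eight consecutive blocks. By the choice of $w$, the two types differ for one of the middle six. The corresponding overlap contains $m(m+1)$ consecutive integers in its interior. By the Chinese remainder theorem there is thus a scheduled time $j'$ for $Z^{\sigma'}$ such that $j:=\kappa(j')$ is a scheduled time for $Z^\sigma$ of the other type. Both $j'\in I$ and $j\in\iota(I)$ are at distance at least $B-L>m$ from the ends of these intervals.

We may exchange $\gamma$ and $\gamma'$, replacing $h,I,\iota$ by $h^{-1},\iota(I),\iota^{-1}$. This preserves the relation $j+j'+L=\theta$ in case (i), and the relation $j=\iota(j')$ in case (ii). So we may assume that $j'$ has type $0$ and $j$ has type $1$.

Let $g,\omega$ and $g',\omega'$ be given by Lemma \ref{Itinerary} for $(\gamma,j)$ and $(\gamma',j')$ respectively. Thus $\omega\in\Gamma_1$ and $\omega'\in\Gamma_0$. Put $x:=hg'$ and $z:=\gamma(\iota(j'+m))$. Then
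\begin{equation}\label{Transfer}
d\big(x,\gamma(\iota(j'))\big)\le C+M'\quad\text{and}\quad\gp z{x\omega'}_x\geq m-C-M'.
\end{equation}

(i) Here $\iota(j')=j+L$ and $z=\gamma(j+L-m)$. We have $\gp1z_{\gamma(j+L)}=m$, and so $\gp1z_x\geq m-C-M'$. Combining this with \eqref{Transfer} gives
\[
\gp{x^{-1}}{\omega'}=\gp1{x\omega'}_x\geq m-C-M'-\delta\geq R .
\]
The element $y:=g^{-1}x$ satisfies $|y|\le L+2C+M'\le2L$. Hence $y\in E(g)$ by \eqref{DefE}, and Lemma \ref{Itinerary}(iii) gives $\gp y\omega\le R_0$.

On the other hand, $\gp{\gamma(j+L)}{\gamma(j+m)}_{\gamma(j)}=L$. Moving the base point to $g$ and the first argument to $x$ yields
\[
\gp y{g^{-1}\gamma(j+m)}\geq L-2C-M'.
\]
By Lemma \ref{Itinerary}(ii) and (H1), we obtain $\gp y\omega\geq L-2C-M'-\delta>R_0$. This is a contradiction.

(ii) Here $\iota(j')=j$ and $z=\gamma(j+m)$. The element $y:=g^{-1}x$ satisfies $|y|\le2C+M'$. Moving the base point in \eqref{Transfer} from $x$ to $g$ gives $\gp z{x\omega'}_g\geq m-3C-2M'$. By Lemma \ref{Itinerary}(ii) we also have $\gp z{g\omega}_g\geq m-C$. Therefore
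\[
\gp\omega{y\omega'}=\gp{g\omega}{x\omega'}_g\geq m-3C-2M'-\delta>R',
\]
which contradicts \eqref{Separated}.
\end{proof}

\section{Proofs of the main results}\label{SecProofs}

We can now verify the criterion of Section \ref{SecCriterion}, by counting long segments of the rays to $Z^+$ and $Z^-$.

\begin{theorem}[Quasimorphisms from general position]\label{Precise}
Let $G$ be a torsion-free hyperbolic group whose boundary is a Peano continuum.
\begin{enumerate}[(i)]
\item If $\partial G$ has $(A_3)$, then there are a homogeneous quasimorphism $\phi$ and a linking set $A^+$ with $\phi>D(\phi)$ on $A^+$.
\item If $\partial G$ has $(A_2)$, then $\phi$ can be chosen so that, in addition, $\phi<-D(\phi)$ on a linking set $A^-$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (ii). Put
\[
K:=5D+2c+1,\qquad\ell:=10B,\qquad n:=K\ell,
\]
and let $Z^\pm$ be as in Construction \ref{Schedule}. Let $\cW$ consist of all translates of the following pairs, where $0\le t\le n-\ell$:
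\begin{itemize}
\item $(\gamma'(t),\gamma'(t+\ell))$, for rays $\gamma'$ to points of $Z^+$;
\item $(\gamma'(t+\ell),\gamma'(t))$, for rays $\gamma'$ to points of $Z^-$.
\end{itemize}

Let $\gamma$ be a ray to a point of $Z^+$. The route $\gamma(0),\gamma(\ell),\dots,\gamma(K\ell)$ shows that $d_\cW(1,\gamma(n))\le n-K$. We claim that $d_\cW(\gamma(n),1)=n$.

If not, then an optimal route from $\gamma(n)$ to $1$ has a step $(p,q)\in\cW$. By Lemma \ref{Counting}(i), the vertices $p$ and $q$ are $M$-close to $\gamma(t_p)$ and $\gamma(t_q)$ for some $t_p,t_q\in[0,n]$, and $t_p-t_q\geq\ell-4M>0$. There are two cases.
\begin{itemize}
\item Suppose that $(p,q)=(h\gamma'(t),h\gamma'(t+\ell))$, with $\gamma'$ a ray to $Z^+$. Then we put $\i\!\!\!\phantom{}\iota(u):=t_p-(u-t)$.
\item Suppose that $(p,q)=(h\gamma'(t+\ell),h\gamma'(t))$, with $\gamma'$ a ray to $Z^-$. Then we put $\iota(u):=t_q+(u-t)$.
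\end{itemize}
Let $I:=[t+B/2,\,t+\ell-B/2]$. Since $B/2\geq4M$, we have $\iota(I)\subset[t_q,t_p]$. By Notation \ref{Fellow}, the hypothesis of Proposition \ref{Direction} holds. The first case contradicts part (i) of that proposition, and the second case contradicts part (ii). This proves the claim.

Hence $f_\cW(\gamma(n))\geq K$. Exchanging the roles of $Z^+$ and $Z^-$ reverses all pairs in $\cW$ and changes the sign of $f_\cW$. So the same argument gives $f_\cW(\gamma(n))\le-K$ for every ray $\gamma$ to a point of $Z^-$.

The sets $A^\pm:=Z^\pm[n]$ are linking by Lemma \ref{Discretize}. Since $f_\cW$ is $2$-Lipschitz, we have $\pm f_\cW\geq K-2c$ on $A^\pm$. The homogenization $\phi$ of $f_\cW$ satisfies $|\phi-f_\cW|\le D$, and hence $D(\phi)\le4D$. Thus
\[
\pm\phi\geq K-2c-D>4D\geq D(\phi)\quad\text{on }A^\pm .
\]

For (i), let $\cW$ contain only the pairs coming from $Z^+$. Then only the first of the two cases occurs, and Proposition \ref{Direction}(i) does not require $(A_2)$.
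\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{OneSided}]
By Proposition \ref{BoundaryProps} below, the boundary is a Peano continuum. It has $(A_2)$ in the setting of Theorem \ref{Main}, and $(A_3)$ in the setting of Theorem \ref{OneSided}. The existence statements therefore follow from Theorem \ref{Precise} and Proposition \ref{Criterion}.

Now let $\phi$ be as in Theorem \ref{Precise}(ii), and let $\psi$ be any homogeneous quasimorphism. The sets $A^\pm$ are finite, and $D(\psi+t\phi)\le D(\psi)+tD(\phi)$ for $t>0$. So for large $t$, both $t\phi$ and $\psi+t\phi$ satisfy the hypotheses of Proposition \ref{Criterion}(ii). Their difference is $\psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Examples}]
Spheres of dimension at least three have $(A_2)$ by general position. The Menger curve has $(A_2)$ by \cite{Bestvina}. Hence (i) and (ii) follow from Theorem \ref{Precise} and Proposition \ref{Criterion}. For the boundaries of random groups, see \cite{DGP}.

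For (iii), let $P$ be the graph product of five copies of $\Z/3\Z$ over a pentagon, and let $G$ be the kernel of the natural map $P\to(\Z/3\Z)^5$. Then $G$ acts freely and cocompactly on a two-dimensional right-angled Fuchsian building, whose boundary is the Menger curve \cite{Bourdon}. So $G$ fibres approximately by (ii). We have
\[
\chi(P)=1-5\cdot\tfrac23+5\cdot\big(\tfrac23\big)^2=-\tfrac19,
\]
and thus $\chi(G)=-27$. Since $\chi(G)=b_2^{(2)}(G)-b_1^{(2)}(G)$, we conclude that $b_1^{(2)}(G)\geq27$.
\end{proof}

\appendix

\section{Background on arcs in boundaries}\label{AppBoundary}

Here we deduce the topological hypotheses of Theorem \ref{Precise} from known results.

\begin{proposition}\label{BoundaryProps}
Let $G$ be a non-trivial torsion-free hyperbolic group without cyclic splittings. Then $\partial G$ is a Peano continuum with $(A_3)$. If $\partial G$ is not planar, then it has $(A_2)$.
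\end{proposition}

\begin{proof}
By Stallings' theorem $G$ is one-ended. Hence $\partial G$ is a Peano continuum without cut points \cite{BM,Swarup}. Surface groups split over $\Z$, so $G$ is not Fuchsian. By Bowditch \cite{Bowditch}, a one-ended non-Fuchsian hyperbolic group whose boundary has a local cut point splits over a two-ended subgroup. Thus $\partial G$ has no local cut points.

Suppose first that $\partial G$ is not planar. By Claytor \cite{Claytor}, a non-planar Peano continuum without cut points contains a non-planar finite graph $\Theta$. Here $\Theta\neq\partial G$, since graphs have local cut points. Given a non-empty open set $U\subset\partial G$, choose $g\in G$ with attracting fixed point in $U$ and repelling fixed point outside $\Theta$. Then $g^k\Theta\subset U$ for large $k$, so $U$ is not planar. By Krupski and Patkowska \cite{KP}, a Peano continuum with no local cut points and no non-empty planar open subset has the disjoint arcs property.

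Now suppose that $\partial G$ is planar. If it has dimension two, then it contains an open disc, and so it is homeomorphic to $S^2$ \cite[Thm.~4.4]{KB}. In this case $(A_3)$ follows from general position of piecewise linear paths. If it has dimension one, then it is homeomorphic to the standard Sierpi\'nski carpet \cite[Thm.~4]{KK}.

To treat the carpet, let $u\in(0,1)$ belong to the middle-thirds Cantor set. In each square retained at the $k$-th stage, draw the horizontal and the vertical segment at relative position $u$. The union $N_k(u)$ of these crosses lies in the carpet. The crosses of two squares sharing a side meet, and two retained squares sharing only a corner both share a side with a third retained square. So for large $k$ any given path is uniformly close to a path in $N_k(u)$. A point of $N_k(u)$ has a coordinate congruent to $3^{-k}u$ modulo $3^{-k}$. Therefore $N_k(u_1)\cap N_k(u_2)\cap N_k(u_3)=\emptyset$ for distinct $u_1,u_2,u_3$, which proves $(A_3)$.
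\end{proof}

\end{document}
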